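\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\F}{\mathbf F}
\newcommand{\B}{\mathbf B}
\newcommand{\gp}[1]{\langle #1\rangle}

\title{A short proof that Burnside groups of large exponent are infinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Ivanov and Lysenok that free Burnside groups of rank at least two are infinite for all sufficiently large exponents, even or odd. Apart from basic hyperbolic geometry, the only input is the one-step small cancellation theorem of Delzant and Gromov. Even torsion is controlled by a condition on five conjugates lying in a finite subgroup, which passes to each quotient by means of a single quarter-turn.
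\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Historical background}
Write $\B_r(n)$ for the quotient of the free group $\F_r$ by the subgroup generated by all $n$-th powers. Every $r$-generated group satisfying the law $x^n=1$ is a quotient of it. So Burnside's question of 1902 \cite{Bur}, whether such groups must be finite, is a question about $\B_r(n)$. For large odd $n$ the answer is negative, by work of Novikov and Adian \cite{NA}. Other proofs were found by Ol'shanski\u\i\ \cite{Ols}, by Delzant and Gromov \cite{DG}, and by Atkarskaya, Rips and Tent \cite{ART}, whose bound has recently been lowered (see for instance \cite{JR}).

Even exponents are harder, because the finite subgroups are no longer cyclic and have unbounded order. Ivanov \cite{Iva} and Lysenok \cite{Lys96} settled this case independently, in papers of some three and two hundred pages. Coulon \cite{Cou18} later extended the method of Delzant and Gromov to it. His proof is the shortest that we know, and it is our starting point.

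\subsection*{Main result}
We give a simpler proof of the following theorem.

\begin{theo}[Ivanov, Lysenok]\label{main}
There is an integer $n_0$ such that $\B_r(n)$ is infinite for all $r\ge2$ and all $n\ge n_0$.
\end{theo}

We quote standard facts on hyperbolic spaces and the small cancellation theorem of \cite{DG,Cou14}. The latter describes a single quotient and makes no assumption on torsion. We assume no statement from \cite{Iva,Lys96,Cou18}, and the odd case comes out of the same induction. As in \cite{Cou18}, the bound $n_0$ is not made explicit. We do not treat the more general group actions considered there.

\subsection*{A geometric approach}
Following \cite{DG}, we obtain $\B_2(n)$ as a direct limit of hyperbolic groups. Each comes from the previous one by killing the $n$-th powers of some elements of small translation length. This can go on as long as the axes of these elements have uniformly bounded overlap. That bound reduces to a property of \emph{chains} $g_i=h^igh^{-i}$: if a fixed number of consecutive terms generate a finite group, then $h$ should normalize that group. This property was studied by Lysenok \cite{Lys96,Lys07} and underlies the $\nu$-invariant of \cite{Cou16,Cou18}.

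\medskip\noindent\textbf{Chains.}
The difficulty is to pass this property to a quotient. A new finite subgroup fixes a cone point and maps to a dihedral group. The two end terms of a chain may map to distinct reflections while the other terms map to the identity. Such a chain lifts to one that generates an infinite group. For this reason \cite{Cou18} carries chains generating infinite groups through the induction, which requires a long case analysis.

We impose instead a hypothesis on the commutator of the two end terms (condition (A4) below). It forces the two reflections to commute, so that they are conjugate by a quarter-turn. Conjugating the last term then gives a chain that lifts to a \emph{finite} group (Proposition~\ref{chainstep}). The extra hypothesis is removed by using (A4) twice: first for a chain of commutators, where it holds because finite subgroups are metabelian, and then for the original chain (Lemma~\ref{chains}). The strong $\nu$-invariant, dihedral germs and dihedral pairs of \cite{Cou18} are not needed.

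\medskip\noindent\textbf{Lifts.}
We also need to know that two lifts of a finite subgroup are conjugate. In \cite{Cou18} this is proved by comparing cones with hyperbolic discs and lifting paths through cone points. We observe that the conjugacy class of a lift is locally constant along a geodesic of almost fixed points, the passage near a cone point being a computation in a virtually cyclic group (Proposition~\ref{unique}). No angles in the cones have to be estimated.

\medskip\noindent\textbf{Borrowed ideas.}
The rescaling scheme and the two geometric invariants come from \cite{DG}, and the use of chains in the Margulis lemma from \cite{Cou16}. Embedding finite subgroups in products of dihedral groups goes back to Ivanov and Lysenok. The identity \eqref{law} is Lysenok's \cite[Proposition~15.10]{Lys96}. Our quarter-turn is a variant of Ivanov's \cite[Lemma~16.2]{Iva}, which is also used to modify chains in \cite{Cou18}. The twist by a central half-turn in Proposition~\ref{elemstep} is taken from \cite{Cou18}. Our contribution is the induction on (A4) with its double use, and the short treatment of lifts.

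\subsection*{Outline of the paper}
Section~\ref{sec:hyp} recalls some hyperbolic geometry. Section~\ref{sec:inv} states the four induction hypotheses and derives a Margulis lemma from them. Section~\ref{sec:sc} shows that they survive one small cancellation quotient. Section~\ref{sec:per} passes to the limit.

\section{Hyperbolic geometry}\label{sec:hyp}

\subsection{General facts}
We write $|x-y|$ for distances and $(x,y)_w=\frac12(|x-w|+|y-w|-|x-y|)$ for Gromov products. Let $\delta>0$. A space is \emph{$\delta$-hyperbolic} if it satisfies, for all points, the equivalent four point inequalities
\begin{align}
(x,z)_w&\ge\min\{(x,y)_w,(y,z)_w\}-\delta,\label{four1}\\
|x-y|+|z-w|&\le\max\{|x-z|+|y-w|,\ |x-w|+|y-z|\}+2\delta.\label{four2}
\end{align}
A subset $Y$ is \emph{strongly quasi-convex} if $d(x,Y)\le(y,y')_x+2\delta$ for all $x$ and all $y,y'\in Y$, and the length metric of $Y$ exceeds the ambient metric by at most $8\delta$.

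A set of isometries \emph{moves $x$ by at most $d$} if each of its elements does. The stable translation length of an isometry is $\|g\|=\lim_k|g^kx-x|/k$. It satisfies $\|g^k\|=|k|\,\|g\|$ and $\|g\|\le|gx-x|$ for every $x$.

An action is \emph{geometric} if it is a proper cocompact isometric action on a proper geodesic space. Let $G$ act geometrically on a $\delta$-hyperbolic space $X$. A subgroup is \emph{elementary} if it is virtually cyclic, possibly finite. Each $g\in G$ of infinite order lies in a unique maximal elementary subgroup $E(g)$, which is its own normalizer. An infinite elementary group has a largest finite normal subgroup, and the quotient by it is $\Z$ or the infinite dihedral group $\D_\infty$.

There is a universal constant $c\ge100$ for which the following standard facts hold; see \cite[Chapitres~9--10]{CDP} and \cite[Section~2]{Cou14}.
\begin{itemize}
\item[(H1)] An isometry that moves $x$ and $y$ by at most $d$ moves every point of a geodesic $[x,y]$ by at most $d+c\delta$.
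\item[(H2)] A finite subgroup of $G$ moves some point by at most $c\delta$.
\item[(H3)] If $g$ has finite order, then $|g^2x-x|\le|gx-x|+c\delta$ for all $x$.
\item[(H4)] Each maximal infinite elementary subgroup $E$ has a \emph{cylinder} $Y_E$, a closed neighbourhood of the union of the geodesics joining its two limit points. It is strongly quasi-convex, $E$ acts on it cocompactly, and $uY_E=Y_{uEu^{-1}}$ for $u\in G$. Every $g\in E$ of infinite order moves every point of $Y_E$ by at most $\|g\|+c\delta$.
\end{itemize}

\subsection{Isometries along a segment}

\begin{lemm}\label{translate}
Let $\gamma\colon[0,\ell]\to X$ be a geodesic whose endpoints are moved by at most $d$ by an isometry $g$. There is $\tau\in[-d,d]$ such that
\[
|g\gamma(s)-\gamma(s+\tau)|\le6\delta\qquad\text{whenever}\quad d+3\delta\le s\le\ell-d-3\delta .
\]
\end{lemm}

\begin{proof}
Put $x=\gamma(0)$, $y=\gamma(\ell)$, $w=g\gamma(s)$ and $\tau=|x-gy|-\ell$. We have $(gx,gy)_w=0$, while $(gx,x)_w\ge s-d\ge3\delta$ and likewise $(gy,y)_w\ge3\delta$. By \eqref{four1} we get first $(x,gy)_w\le\delta$ and then $(x,y)_w\le2\delta$. Since $|gy-w|=\ell-s$, these inequalities give
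\[
s+\tau\le|x-w|\le s+\tau+2\delta,\qquad |y-w|\le\ell-s-\tau+4\delta .
\]
Now \eqref{four2} with $z=\gamma(s+\tau)$ yields $\ell+|z-w|\le\ell+6\delta$.
\end{proof}

\section{Invariants of a group action}\label{sec:inv}

\subsection{Admissible actions}
Let $\D_n$ be the dihedral group of order $2n$. We count its identity element as a rotation. From now on the exponent $n\ge3$ is \emph{either odd or divisible by $512$}, and we set
\[
M=\begin{cases}\Z/n\Z\subset\D_n&\text{if $n$ is odd},\\ \D_n&\text{if $n$ is even}.\end{cases}
\]
In both cases $M$ has exponent $n$. A \emph{power} of $M$ is a finite direct product $M^k$.

We write $[x,y]=xyx^{-1}y^{-1}$. When two elements $g,h$ are given, we write $g_i=h^igh^{-i}$. Squares and commutators in $\D_n$ are rotations. So in a power of $M$, all squares and commutators commute with each other. In particular $h^2$ commutes with $[h,g]=g_1g_0^{-1}$, which means that
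\begin{equation}\label{law}
g_3g_2^{-1}=g_1g_0^{-1}.
\end{equation}

The next definition depends on a real number $L>0$ and an integer $m\ge1$. Their values are fixed in Section~\ref{sec:setting}.

\begin{defi}
A geometric action of $G$ on a $\delta$-hyperbolic space $X$ is \emph{$\delta$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] Every element of infinite order satisfies $\|g\|\ge\delta/m$.
\item[(A2)] If a finite set generates a non-elementary subgroup and moves two points $x,y$ by at most $2c\delta$, then $|x-y|\le L\delta$.
\item[(A3)] If $F$ is a finite normal subgroup of an elementary subgroup $E$, then some homomorphism from $E$ to a power of $M$ is injective on $F$.
\item[(A4)] Let $g,h\in G$, and let $N$ be a subgroup generated by at most three elements and normalized by $h$. If $\gp{N,g_0,\dots,g_4}$ is finite and $[g_0,g_4]\in N$, then \eqref{law} holds.
\end{itemize}
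\end{defi}

These conditions are unchanged if the metric and $\delta$ are multiplied by the same factor. Taking $E=F$ in (A3) shows that every finite subgroup of $G$ embeds in a power of $M$. For the rest of this section the action of $G$ on $X$ is $\delta$-admissible.

\subsection{Chains}

\begin{lemm}\label{chains}
Let $g,h\in G$. If $\gp{g_0,\dots,g_9}$ is elementary, then so is $\gp{g,h}$.
\end{lemm}

\begin{proof}
Let $P=\gp{g_0,\dots,g_8}$. Suppose first that $P$ is infinite. Then $P$ and $hPh^{-1}$ lie in the same maximal elementary subgroup. This subgroup is therefore normalized by $h$, so it contains $h$ as well as $g$.

Suppose now that $P$ is finite. The commutators $u_i=[g_i,g_{i+4}]=h^iu_0h^{-i}$, for $0\le i\le4$, lie in $P$, and they commute by (A3). Apply (A4) to $u_0$, $h$ and the trivial subgroup. It shows that $u_3$ belongs to the finite group $N=\gp{u_0,u_1,u_2}$, so $h$ normalizes $N$. Since $N\subset P$ and $[g_0,g_4]=u_0\in N$, we can now apply (A4) to $g$, $h$ and $N$. It shows that $g_3\in\gp{g_0,g_1,g_2}$. Hence $h$ normalizes this finite group, and $\gp{g,h}$ is finite-by-cyclic.
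\end{proof}

\subsection{A Margulis lemma}

\begin{prop}\label{margulis}
If a finite set $S\subset G$ generates a non-elementary subgroup and moves two points $x,y$ by at most $d$, then $|x-y|\le50d+(L+6)\delta$.
\end{prop}

\begin{proof}
Suppose not. Let $\gamma\colon[0,\ell]\to X$ be a geodesic from $x$ to $y$, and put $s_1=25d+3\delta$ and $s_2=\ell-s_1$. The points $p_j=\gamma(s_j)$ are more than $L\delta$ apart. By (A2), a finite set that moves both by at most $2c\delta$ generates an elementary subgroup.

Lemma~\ref{translate} attaches a number $\tau_a\in[-d,d]$ to each $a\in S$. For a word $w$ in $S^{\pm1}$, let $\tau_w$ be the signed sum of the numbers attached to its letters. If $w$ has length $k\le22$, we can apply the lemma one letter at a time, since all parameters involved stay within $22d$ of $s_j$. This gives
\begin{equation}\label{word}
|wp_j-\gamma(s_j+\tau_w)|\le6k\delta .
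\end{equation}

Assume that all elements of $S$ have finite order. For $a\in S$, (H3) and \eqref{word} give $2|\tau_a|-12\delta\le|\tau_a|+(c+6)\delta$. Thus $a$ moves $p_j$ by at most $|\tau_a|+6\delta\le(c+24)\delta\le2c\delta$. So $\gp S$ is elementary, a contradiction.

Hence $S$ contains an element $h$ of infinite order. Let $a\in S$ and $g=[a,h]$. Each of $g_0,\dots,g_9$ is a word $w$ of length at most $22$ with $\tau_w=0$, so it moves $p_1$ and $p_2$ by at most $132\delta\le2c\delta$. These ten elements therefore generate an elementary subgroup. By Lemma~\ref{chains}, $\gp{g,h}=\gp{aha^{-1},h}$ is elementary. It follows that $a$ normalizes $E(h)$, so $a\in E(h)$. Thus $S\subset E(h)$, again a contradiction.
\end{proof}

\section{Small cancellation theory}\label{sec:sc}

\subsection{General setting}\label{sec:setting}
Let $G$ act geometrically on a $\delta$-hyperbolic space $X$. Let $\mathcal Q$ be a family of pairs $(H,Y)$, where $Y\subset X$ is strongly quasi-convex and $H$ is a subgroup of $G$ acting cocompactly on $Y$. Assume that $\mathcal Q$ is invariant under $u\cdot(H,Y)=(uHu^{-1},uY)$ and has finitely many orbits. Writing $Y^{+5\delta}$ for the $5\delta$-neighbourhood of $Y$, put
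\begin{align*}
\Delta(\mathcal Q)&=\sup\{\operatorname{diam}(Y_1^{+5\delta}\cap Y_2^{+5\delta}):(H_1,Y_1)\ne(H_2,Y_2)\in\mathcal Q\},\\
T(\mathcal Q)&=\inf\{|hx-x|:x\in X,\ (H,Y)\in\mathcal Q,\ h\in H\setminus\{1\}\}.
\end{align*}

For $\rho>0$, the \emph{cone-off} $\dot X$ is the length space obtained by attaching to $X$ a hyperbolic cone of radius $\rho$ along each $Y$. The group $G$ acts on it by isometries, and its set $\mathcal V$ of apices is in equivariant bijection with $\mathcal Q$. We use only two features of this construction \cite[Section~5, in particular Lemmas~5.7 and~5.8]{Cou14}.
\begin{itemize}
\item[(C1)] The inclusion $X\to\dot X$ is $1$-Lipschitz. Two points of $X$ that are less than $2\rho$ apart in $\dot X$ are at most $\pi\sinh\rho$ apart in $X$.
\item[(C2)] Each apex is at distance at least $\rho$ from $X$ and at least $2\rho$ from the other apices. Each point of $\dot X\setminus X$ lies on a path of length $\rho$ from an apex to $X$.
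\end{itemize}

Let $K$ be the normal subgroup generated by the groups $H$. Put $\bar G=G/K$ and $\bar X=\dot X/K$, with $|\bar x-\bar y|=\inf_{u\in K}|ux-y|_{\dot X}$. The images of the apices are called the apices of $\bar X$. They too are at least $2\rho$ apart.

The following theorem is due to Delzant and Gromov \cite[Th\'eor\`emes~5.2.5 and~5.5.2]{DG}. In this form it is \cite[Theorem~6.11]{Cou14}, together with the results on rotation families in \cite[Section~3, in particular Corollary~3.12 and Proposition~3.15]{Cou14}.

\begin{theo}\label{sc}
There are universal positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ such that the following hold whenever $\rho\ge\rho_0$, $\delta\le\delta_0$, $\Delta(\mathcal Q)\le\Delta_0$ and $T(\mathcal Q)\ge10\pi\sinh\rho$.
\begin{enumerate}
\item The space $\bar X$ is $\delta_1$-hyperbolic, and $\bar G$ acts on it geometrically.
\item If $v$ is the apex of $(H,Y)$, then $K\cap\operatorname{Stab}(v)=H$.
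\item For $x\in\dot X$ and $u\in K\setminus\{1\}$, we have $|ux-x|_{\dot X}\ge\min\{2d(x,\mathcal V),\rho/5\}$.
\end{enumerate}
\end{theo}

We allow $\mathcal Q$ to be empty, in which case $\bar X=X$ and there are no apices.

\medskip\noindent\textbf{The constants.}
We now fix, in this order,
\begin{gather*}
\rho=\max\{\rho_0,1000c\delta_1\},\qquad \eta=\rho/100,\qquad b=\pi\sinh\rho,\qquad L=4c+(50b+1)/\delta_1,\\
\delta=\min\{\delta_0,\ \delta_1/2,\ \Delta_0/L,\ 1/(L+6)\},\qquad m=\lceil b/\delta\rceil,\qquad n_1=\lceil 10bm/\delta\rceil .
\end{gather*}
Note that $\eta\ge10c\delta_1$. For the rest of this section, $n\ge n_1$ and the action of $G$ on $X$ is $\delta$-admissible.

\medskip\noindent\textbf{The relations.}
Let $\mathcal E$ be the set of subgroups $E(g)$, where $g$ has infinite order and $\|g\|\le\delta$. Take $E\in\mathcal E$, with largest finite normal subgroup $F$. Identify $E/F$ with $\D_\infty$ or with its translation subgroup $\Z$, and choose $t\in E$ whose image generates $\Z$. By (A3), the projection to $E/F$ is the first coordinate of an embedding
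\begin{equation}\label{embed}
E\hookrightarrow\D_\infty\times M^k .
\end{equation}
Since $M$ has exponent $n$, this embedding sends $H=\gp{t^n}$ onto $n\Z\times\{1\}$. So $H$ is normal in $E$ and does not depend on the choice of $t$. Let $\mathcal Q$ be the family of all pairs $(H,Y_E)$ obtained in this way.

\begin{lemm}
The family $\mathcal Q$ satisfies the hypotheses of Theorem~\ref{sc}.
\end{lemm}

\begin{proof}
The family is $G$-invariant. By (H4), an element of infinite order with $\|g\|\le\delta$ moves some point by at most $2c\delta$. Such elements fall into finitely many conjugacy classes because the action is geometric, so $\mathcal Q$ has finitely many orbits. By (A1), $T(\mathcal Q)\ge n\delta/m\ge10b$.

Let $E(g)\neq E(g')$, with $\|g\|,\|g'\|\le\delta$. Then $\gp{g,g'}$ is non-elementary. By (H4), $g$ and $g'$ move every point that is $5\delta$-close to both cylinders by at most $(c+11)\delta\le2c\delta$. So (A2) gives $\Delta(\mathcal Q)\le L\delta\le\Delta_0$.
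\end{proof}

Our goal is to show that the action of $\bar G$ on $\bar X$ is $\delta_1$-admissible.

\subsection{Apex stabilizers}
For each apex $\bar v$ of $\bar X$, fix a preimage $v\in\mathcal V$, and let $E,F,t,H$ be the associated data. The stabilizer of $v$ in $G$ is $E$. By Theorem~\ref{sc}(2), the stabilizer of $\bar v$ in $\bar G$ is the finite group $W=E/H$. The map \eqref{embed} induces an embedding
\[
W\hookrightarrow\D_n\times M^k,
\]
whose first coordinate we denote by $\psi$. If $n$ is odd, then $G$ has no element of even order by (A3), so neither $E/F$ nor $\psi(W)$ contains a reflection. Thus $W$ embeds in $M^{k+1}$ for both parities of $n$.

An element $w\in W$ is a \emph{strict rotation at $\bar v$} if $\psi(w)$ is a non-trivial rotation. A subgroup $A$ of $W$ contains no strict rotation exactly when $\psi(A)$ is trivial or generated by one reflection.

A \emph{lift} of a subgroup $A$ of $\bar G$ is a homomorphism $\sigma\colon A\to G$ whose composition with $G\to\bar G$ is the identity of $A$. Two lifts are \emph{conjugate} if they differ by an inner automorphism of $G$.

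\begin{lemm}\label{apex}
A subgroup $A$ of $W$ has a lift with values in $E$ if and only if it contains no strict rotation. Any two such lifts are conjugate.
\end{lemm}

\begin{proof}
A preimage in $E$ of a strict rotation projects to a non-trivial translation in $E/F$, so it has infinite order. This proves necessity. Conversely, suppose that $A$ contains no strict rotation. Choose a subgroup of $E/F$ of order at most two that maps isomorphically onto $\psi(A)$. Its preimage in $E$ is finite, so it meets $H$ trivially and maps isomorphically onto $\psi^{-1}(\psi(A))\supset A$. This gives a lift.

Let $\sigma,\sigma'\colon A\to E$ be two lifts, and let $A_0=A\cap\ker\psi$. The elements of finite order in $FH$ lie in $F$, so both lifts send $A_0$ into $F$. As $F\cap H=\{1\}$, they agree on $A_0$. Suppose that $A\ne A_0$. Then $n$ is even and $A=\gp{A_0,a}$, where $\psi(a)$ is a reflection. Write $\sigma'(a)=t^{jn}\sigma(a)$.

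Under \eqref{embed}, the coordinates of $t^{n/2}$ in $M^k$ are central and have order at most two. Checking each coordinate shows that $t^{n/2}$ commutes with $F$ and is inverted by $\sigma(a)$. Hence conjugation by $t^{jn/2}$ fixes $\sigma(A_0)$ pointwise and sends $\sigma(a)$ to $t^{jn}\sigma(a)=\sigma'(a)$.
\end{proof}

\begin{lemm}\label{turns}
Assume that $n$ is even.
\begin{enumerate}
\item There is a central involution $z\in W$ such that $\psi(z)$ is the rotation of order two.
\item Given $s_1,\dots,s_6\in\ker\psi$, there is $q\in W$ commuting with every $s_j$, such that $\psi(q)$ is a rotation of order four and $[q,w]$ is central in $W$ for all $w\in W$.
\end{enumerate}
\end{lemm}

\begin{proof}
We compute in $\D_n^{k+1}$. Let $\bar t$ be the image of $t$, so that $\psi(\bar t)$ is a rotation of order $n$. For (1), take $z=\bar t^{\,n/2}$. For (2), define
\[
q_0=\bar t^{\,n/256},\qquad q_j=q_{j-1}\,s_jq_{j-1}s_j^{-1},\qquad q=q_6 .
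\]
Since $n/256$ is even, all coordinates of $q_0$ are rotations. Step $j$ squares the coordinates in which $s_j$ is a rotation, and kills those in which $s_j$ is a reflection. So a coordinate of $q$ is trivial if some $s_j$ is a reflection there, and it agrees with that of $\bar t^{\,n/4}$ otherwise. Thus $q$ commutes with each $s_j$, and $\psi(q)=\psi(\bar t)^{n/4}$. Every coordinate of $q$ is a rotation of order dividing four. Every coordinate of $[q,w]$ is therefore a rotation of order at most two, hence central.
\end{proof}

\subsection{Lifting properties}
Call a point of $\dot X$ or $\bar X$ \emph{thick} if it is at distance at least $\rho/10$ from every apex. The points of $X$ are thick, and a point of $\dot X$ is thick if and only if its image is.

Let $x\in\dot X$ be thick, and suppose that $a\in\bar G$ moves $\bar x$ by less than $\eta$. By definition of the quotient metric, $a$ has a preimage $\sigma_x(a)\in G$ that moves $x$ by less than $\eta$ in $\dot X$. By Theorem~\ref{sc}(3), no other preimage of $a$ moves $x$ by less than $10\eta$. The following rules hold whenever all their terms are defined. The first three follow from this uniqueness, and the last two from (C2) and (C1).
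\begin{itemize}
\item[(L1)] $\sigma_x(aa')=\sigma_x(a)\sigma_x(a')$.
\item[(L2)] $\sigma_x(a)=\sigma_y(a)$ if $|x-y|_{\dot X}<\eta$.
\item[(L3)] $\sigma_{ux}(a)=u\sigma_x(a)u^{-1}$ for $u\in K$.
\item[(L4)] If $x$ is within $\rho/2$ of an apex $v$, then $\sigma_x(a)$ fixes $v$.
\item[(L5)] If $x\in X$, then $\sigma_x(a)$ moves $x$ by at most $b$ for the metric of $X$.
\end{itemize}
In particular, if a subgroup $A$ of $\bar G$ moves $\bar x$ by less than $\eta$, then $\sigma_x$ is a lift of $A$.

\begin{lemm}\label{dichotomy}
A finite subgroup $A$ of $\bar G$ that has no lift fixes an apex $\bar v$ and contains a strict rotation at $\bar v$. A strict rotation at $\bar v$ fixes no other apex.
\end{lemm}

\begin{proof}
By (H2), $A$ moves some point by at most $c\delta_1<\eta$. This point is not thick, since $A$ has no lift. So it is within $\rho/10$ of an apex $\bar v$. Then $A$ moves $\bar v$ by less than $2\rho$, and hence fixes it. By Lemma~\ref{apex}, $A$ contains a strict rotation at $\bar v$.

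Suppose that $a$ fixes $\bar v$ and another apex. On a geodesic between them, take the point $\bar x$ at distance $\rho/4$ from $\bar v$. It is thick, and $\gp a$ moves it by at most $c\delta_1$, by (H1). Choose a preimage $x$ within $\rho/2$ of $v$. By (L4), $\sigma_x$ is a lift of $\gp a$ with values in $E$. So $a$ is not a strict rotation at $\bar v$, by Lemma~\ref{apex}.
\end{proof}

\begin{prop}\label{unique}
Any two lifts of a finite subgroup $A$ of $\bar G$ are conjugate.
\end{prop}

\begin{proof}
Let $\sigma,\sigma'$ be lifts. By (H2), $\sigma(A)$ moves some $x\in X$ by at most $c\delta<\eta$, so $\sigma=\sigma_x$. Likewise $\sigma'=\sigma_{x'}$ for some $x'\in X$. By (H1), $A$ moves every point of a geodesic $[\bar x,\bar x']$ by at most $2c\delta_1<\eta$. Each thick point $\bar y$ of this geodesic therefore gives lifts $\sigma_y$ of $A$, one for each preimage $y$. By (L3), their conjugacy class depends only on $\bar y$.

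Subdivide the geodesic into steps shorter than $\eta$, and delete the subdivision points that are not thick. It suffices to show that two consecutive remaining points $\bar y,\bar y'$ give the same class. If no point between them was deleted, choose preimages less than $\eta$ apart and use (L2).

Otherwise, the deleted points between them are all within $\rho/10$ of the same apex $\bar v$, since apices are $2\rho$ apart. So we can choose preimages $y,y'$ within $\rho/2$ of $v$. By (L4), $\sigma_y$ and $\sigma_{y'}$ take values in $E$. They are conjugate by Lemma~\ref{apex}.
\end{proof}

\begin{coro}\label{fusion}
Let $\sigma$ be a lift of a finite subgroup $R$ of $\bar G$. Let $P$ be a subgroup of $R$, and let $h\in\bar G$ satisfy $hPh^{-1}\subset R$. Then there is $h'\in G$ such that
\[
h'\sigma(p)h'^{-1}=\sigma(hph^{-1})\qquad\text{for all }p\in P .
\]
\end{coro}

\begin{proof}
Choose a preimage $\tilde h\in G$ of $h$. The map $p\mapsto\tilde h^{-1}\sigma(hph^{-1})\tilde h$ is a lift of $P$. By Proposition~\ref{unique} it has the form $p\mapsto u\sigma(p)u^{-1}$. Take $h'=\tilde hu$.
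\end{proof}

The element $h'$ need not be a preimage of $h$. This will not matter, as (A3) and (A4) ask nothing about its geometry.

\subsection{Structure of elementary subgroups}

\begin{prop}\label{elemstep}
The group $\bar G$ satisfies \textup{(A3)}.
\end{prop}

\begin{proof}
By Lemma~\ref{dichotomy}, a finite subgroup of $\bar G$ embeds in $G$ or lies in an apex stabilizer. In either case it embeds in a power of $M$.

Now let $\bar E$ be an infinite elementary subgroup. It suffices to treat its largest finite normal subgroup $\bar F$. There is no apex $\bar v$ such that $\bar F$ fixes $\bar v$ and contains a strict rotation at $\bar v$. Indeed, $\bar v$ would then be the only apex fixed by $\bar F$, so the infinite group $\bar E$ would fix it. By Lemma~\ref{dichotomy}, $\bar F$ has a lift $\sigma$.

We claim that $\sigma$ extends to a homomorphism $\theta\colon\bar E\to G$, not necessarily a lift. Granting this, $\theta(\bar E)$ is elementary and $\sigma(\bar F)$ is a finite normal subgroup of it. Composing $\theta$ with the homomorphism given by (A3) in $G$ then finishes the proof.

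If $\bar E/\bar F\cong\Z$, then $\bar E=\bar F\rtimes\gp h$. Send $h$ to the element $h'$ given by Corollary~\ref{fusion} for $P=R=\bar F$.

Otherwise $\bar E=A_1*_{\bar F}A_2$, where $\bar F$ has index two in each $A_i$, and we must extend $\sigma$ to each factor $A=A_i$. It is enough to find a homomorphism $\alpha\colon A\to\bar G$ that is the identity on $\bar F$ and whose image has a lift $\sigma'$. For then $\sigma'\circ\alpha$ restricts to a lift of $\bar F$, so a conjugate of it extends $\sigma$ by Proposition~\ref{unique}.

If $A$ has a lift, take the inclusion for $\alpha$. If not, $A$ lies in an apex stabilizer $W$ and contains a strict rotation $a$. Since $\bar F$ contains none, we have $a\notin\bar F$, and $a^2\in\bar F$ forces $\psi(a)^2=1$. So $n$ is even and $\psi(a)=\psi(z)$, with $z$ as in Lemma~\ref{turns}(1). Put $\alpha(x)=x$ for $x\in\bar F$ and $\alpha(x)=xz$ for $x\in A\setminus\bar F$. This is a homomorphism because $z$ is a central involution of $W$. As $\psi(az)=1$, we have $\psi(\alpha(A))=\psi(\bar F)$. Hence $\alpha(A)$ contains no strict rotation, and it has a lift by Lemma~\ref{apex}.
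\end{proof}

\subsection{Invariants of the quotient}
We begin with the key step.

\begin{prop}\label{chainstep}
The group $\bar G$ satisfies \textup{(A4)}.
\end{prop}

\begin{proof}
Let $g,h\in\bar G$ and $N\subset\bar G$ be as in (A4). Set
\[
R=\gp{N,g_0,\dots,g_4},\qquad P=\gp{N,g_0,\dots,g_3},\qquad P'=hPh^{-1}=\gp{N,g_1,\dots,g_4}.
\]

\smallskip\noindent\emph{Case 1: $R$ has a lift $\sigma$.}
Take $h'$ from Corollary~\ref{fusion}. It normalizes $\sigma(N)$, and $h'^i\sigma(g)h'^{-i}=\sigma(g_i)$ for $0\le i\le4$. So (A4) in $G$ applies to $\sigma(g)$, $h'$ and $\sigma(N)$. Projecting its conclusion to $\bar G$ gives \eqref{law}.

\smallskip
In the remaining cases $R$ has no lift. By Lemma~\ref{dichotomy}, it lies in the stabilizer $W$ of an apex $\bar v$ and contains a strict rotation at $\bar v$.

\smallskip\noindent\emph{Case 2: $P$ or $P'$ contains a strict rotation at $\bar v$.}
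The group $P$ fixes $\bar v$ and $h^{-1}\bar v$, while $P'$ fixes $\bar v$ and $h\bar v$. By Lemma~\ref{dichotomy}, $h\bar v=\bar v$. So $g$ and $h$ both lie in $W$. As $W$ embeds in a power of $M$, \eqref{law} holds.

\smallskip\noindent\emph{Case 3: neither does.}
Each of $\psi(P)$ and $\psi(P')$ is trivial or generated by one reflection, and together they generate a group containing a non-trivial rotation. So they are generated by two distinct reflections, and $n$ is even. It follows that $\psi$ is trivial on $P\cap P'$, which contains $N,g_1,g_2,g_3$. Hence the two reflections are $\psi(g_0)$ and $\psi(g_4)$. They commute, because $[g_0,g_4]\in N$. Their product is therefore the rotation of order two.

Apply Lemma~\ref{turns}(2) to $g_1,g_2,g_3$ and three generators of $N$. Let $q$ be the resulting element, and put $h^*=qh$. Then $h^*$ normalizes $N$, and the first five terms of the chain defined by $g$ and $h^*$ are
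\[
g_0,\quad g_1,\quad g_2,\quad g_3,\quad g_4^*=qg_4q^{-1}=[q,g_4]\,g_4 .
\]
Since $[q,g_4]$ is central in $W$, we have $[g_0,g_4^*]=[g_0,g_4]\in N$. Moreover
\[
\psi(g_4^*)=\psi(q)^2\psi(g_4)=\psi(g_0).
\]
So the subgroup $\gp{N,g_0,\dots,g_3,g_4^*}$ of $W$ contains no strict rotation, and it has a lift by Lemma~\ref{apex}. Case~1 applies to $g$, $h^*$ and $N$. Its conclusion \eqref{law} involves only $g_0,\dots,g_3$, which have not changed.
\end{proof}

\begin{prop}\label{geomstep}
The action of $\bar G$ on $\bar X$ satisfies \textup{(A1)} and \textup{(A2)} with $\delta_1$ in place of $\delta$.
\end{prop}

\begin{proof}
We first note the following.
\begin{itemize}
\item[$(*)$] If a subset of $\bar G$ generates an infinite group and moves $\bar y$ by at most $d$, then $\bar y$ is within $d/2$ of the image of $X$.
\end{itemize}
Indeed, if $\bar y$ is not in that image, then by (C2) it lies on a path of length at most $\rho$ from an apex $\bar v$ to the image of $X$. Apex stabilizers are finite, so some element of the subset moves $\bar v$. Hence $2\rho\le2|\bar v-\bar y|+d$, which proves $(*)$.

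\smallskip\noindent\emph{Condition \textup{(A1)}.}
Suppose that $a\in\bar G$ has infinite order and $\|a\|<\delta_1/m$. By (H4), some point is moved by at most $2c\delta_1$ by each of $a,a^2,\dots,a^m$. By $(*)$, there is $x\in X$ whose image they all move by at most $4c\delta_1<\eta$. The element $g=\sigma_x(a)$ has infinite order, and $g^m=\sigma_x(a^m)$ by (L1). By (L5), $\|g\|\le b/m\le\delta$. Thus $E(g)\in\mathcal E$, and $a$ lies in an apex stabilizer. This is impossible, since apex stabilizers are finite.

\smallskip\noindent\emph{Condition \textup{(A2)}.}
Let $\bar S$ be a finite set that generates a non-elementary subgroup and moves $\bar y,\bar y'$ by at most $2c\delta_1$. By (H1), it moves every point of $[\bar y,\bar y']$ by at most $3c\delta_1$. Subdivide this geodesic into steps of length at most $\delta_1$. Using $(*)$, replace each subdivision point by a point in the image of $X$ at distance at most $2c\delta_1$. We obtain points $\bar x_0,\dots,\bar x_l$, each moved by at most $7c\delta_1<\eta$, with consecutive points at most $5c\delta_1<\eta$ apart.

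Choose preimages $x_0,\dots,x_l\in X$ successively, so that $|x_i-x_{i+1}|_{\dot X}<\eta$. By (L2), the maps $\sigma_{x_i}$ all agree on $\bar S$. Their common image $S$ generates a non-elementary subgroup of $G$, since it maps onto $\bar S$. By (L5), $S$ moves $x_0$ and $x_l$ by at most $b$ in $X$. Proposition~\ref{margulis} gives $|x_0-x_l|_X\le50b+(L+6)\delta\le50b+1$. Therefore
\[
|\bar y-\bar y'|\le50b+1+4c\delta_1=L\delta_1 .\qedhere
\]
\end{proof}

\section{Periodic groups}\label{sec:per}

\subsection{Induction step}
We keep the constants of Section~\ref{sec:setting}. The exponent $n\ge n_1$ is still odd or divisible by $512$.

\begin{prop}\label{step}
Let $G$ have a $\delta$-admissible action on $X$. There are a quotient $G'$ of $G$ by a normal subgroup generated by $n$-th powers, a $\delta$-admissible action of $G'$ on a space $X'$, and an equivariant $\frac12$-Lipschitz map $X\to X'$.
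\end{prop}

\begin{proof}
By Theorem~\ref{sc}(1) and Propositions~\ref{elemstep}, \ref{chainstep} and~\ref{geomstep}, the action of $\bar G$ on $\bar X$ is $\delta_1$-admissible. The natural map $X\to\bar X$ is equivariant and $1$-Lipschitz. Take $G'=\bar G$, and let $X'$ be $\bar X$ with its metric multiplied by $\delta/\delta_1\le\frac12$.
\end{proof}

\subsection{Free Burnside groups}

\begin{theo}\label{two}
If $n\ge n_1$ is odd or divisible by $512$, then $\B_2(n)$ is infinite.
\end{theo}

\begin{proof}
Let $G_0=\F_2$ act on its Cayley tree $X_0$, with edges of length $3c\delta$. Every non-trivial element has stable length at least $3c\delta$, so (A1) and (A2) hold. Conditions (A3) and (A4) hold because $G_0$ is torsion-free. Iterating Proposition~\ref{step} gives quotients
\[
G_0\twoheadrightarrow G_1\twoheadrightarrow G_2\twoheadrightarrow\cdots
\]
with $\delta$-admissible actions on spaces $X_k$. Let $K_k$ be the kernel of $\F_2\to G_k$. It is contained in the subgroup $\F_2^{\,n}$ generated by the $n$-th powers.

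Let $g\in\F_2$. Its stable length on $X_k$ is at most $2^{-k}$ times its stable length on $X_0$. For large $k$ this is less than $\delta/m$, so $g$ has finite order in $G_k$ by (A1). Then $g^n\in K_k$ by (A3). Hence $\F_2^{\,n}$ is the increasing union of the subgroups $K_k$.

Suppose that $\B_2(n)$ is finite. Then $\F_2^{\,n}$ has finite index and is finitely generated, so it equals some $K_k$. By (A3), the finite group $G_k=\B_2(n)$ embeds in a power of $M$. In particular its squares commute.

To see that this is false, consider the group of upper unitriangular $3\times3$ matrices over $\Z/e\Z$, where $e=n$ if $n$ is odd and $e=8$ if $n$ is even. Its elements satisfy $(I+U)^n=I+nU+\binom n2U^2=I$. It is generated by the two elementary matrices $x,y$ with an entry $1$ just above the diagonal, so it is a quotient of $\B_2(n)$. But $[x,y]$ is central of order $e$, and thus $[x^2,y^2]=[x,y]^4\ne1$.
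\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $n_0=256\,n_1$, and let $n\ge n_0$ be any integer. If $512$ divides $n$, let $n'=n$. Otherwise let $n'$ be the largest odd divisor of $n$, so that $n'\ge n/256\ge n_1$. In both cases $\B_2(n')$ is infinite by Theorem~\ref{two}, and it is a quotient of $\B_r(n)$ for every $r\ge2$.
\end{proof}

\end{document}
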